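\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\hH}{\widehat{H}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\Hom}{Hom}

\title[Exponential lower bounds for ranks of syzygies]{Exponential lower bounds for the ranks of alternate syzygies and of arithmetically Cohen--Macaulay syzygy bundles in positive characteristic}
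\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite free complex with nonzero homology of finite length over an $n$-dimensional regular local ring of characteristic $2$. We prove that the ranks of the even differentials of $F$, and separately those of the odd differentials, add up to at least $2^{n-2\sqrt{n\log_2n}-6}$. For resolutions, the rank form of the Buchsbaum--Eisenbud--Horrocks conjecture predicts $2^{n-2}$, while the total rank theorem controls only the larger of the two sums.

Consequently, on a hypersurface $f=0$, the maximal Cohen--Macaulay syzygies of a module $N$ of finite length with $f\in\fm\cdot\ann N$ have rank at least $2^{n-o(n)}$, uniformly in $N$ and $f$. The exponent is optimal, and for large $n$ these modules satisfy the Buchweitz--Greuel--Schreyer rank bound. In characteristic $p$ the same holds with base $p^{1/(p-1)}$. The proof iterates the Tate construction, reaching the $k$th Frobenius pull-back with a number of tensor factors linear in $k$, and combines this with a quantitative form of the new intersection theorem.
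\end{abstract}

\maketitle

\section*{Introduction}

There are two basic questions about maximal Cohen--Macaulay (MCM) modules, and about the arithmetically Cohen--Macaulay (aCM) bundles that correspond to them: whether they exist, and how small their rank can be. The first has now been answered in the negative. Anghel \cite{An} found section rings of complex surfaces without graded MCM modules, and counterexamples to Hochster's local conjecture followed in \cite{Ch,OAI,AC}. This note concerns the second question.

On a hypersurface, existence is never in doubt, because every high syzygy is MCM. Buchweitz, Greuel and Schreyer \cite{BGS} conjectured that the rank is necessarily exponential: over an isolated hypersurface singularity in $n$ variables, a nonfree MCM module should have rank at least $2^{\lfloor(n-3)/2\rfloor}$. See \cite{Er} for generic polynomials, and \cite{LRT} for a linear bound for Ulrich bundles. Over a regular local ring of dimension $n$ the analogous prediction goes back to Buchsbaum--Eisenbud \cite{BE} and Horrocks \cite[Problem~24]{Ha}. In its rank form, it says that the $i$th syzygy of a nonzero module of finite length has rank $r_i\ge\binom{n-1}{i-1}$.

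The total rank theorem gives the sum of these inequalities, $\sum_ir_i\ge2^{n-1}$. It is due to Walker \cite{Wa}, and in characteristic $2$ to VandeBogert--Walker \cite{VW}; VandeBogert \cite{Va} recently extended the latter case to complexes. That theorem does not say how the sum is distributed, and a single $r_i$ can account for an arbitrarily large share of it (Section~\ref{sec:example}). On a hypersurface it therefore bounds the number of generators of the syzygies considered below. It bounds their rank only after division by the multiplicity of the hypersurface (Remark~\ref{rem:size}).

We remove this dependence. Theorem~\ref{thm:A} says that, in characteristic $2$, one may delete from $\sum_ir_i$ any collection of pairwise non-adjacent terms, and what remains is still at least $2^{n-o(n)}$. In particular two consecutive syzygies both have rank at least $2^{n-o(n)}$ (Corollary~\ref{cor:consecutive}). Theorem~\ref{thm:B} and Corollary~\ref{cor:C} deduce the rank bound for the MCM modules and aCM bundles given by the Shamash construction. No condition is imposed on degrees, Loewy length, grading or stability beyond the one that makes this construction minimal.

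These results are partial. They prove neither conjecture in full, they do not cover arbitrary MCM modules, and they require positive characteristic. Section~\ref{sec:remarks} identifies the steps responsible.

The idea of bounding a rank through the homology of a tensor power is Walker's \cite{Wa}. The use of the Tate construction for this purpose is VandeBogert's \cite{Va}, and the relation of that construction to Frobenius goes back to Steenrod's operations; see \cite{NS}. Two further ingredients are needed here.

The first is that, in the Tate construction, the $p$th tensor power of a \emph{two-term} complex can be replaced by its Frobenius pull-back (Lemma~\ref{lem:two}). The construction can then be iterated $k$ times with about $(p-1)k$ factors rather than $p^k$, in a pattern like that of Steinberg's tensor product theorem.

The second is an estimate for complexes shorter than the dimension. Modulo a suitable system of parameters, their homology is bounded in terms of the generic rank of their homology, whatever the ranks of their terms (Proposition~\ref{prop:short}). Passing to a system of parameters costs a factor $n!$, by Lech's inequality, and the iteration absorbs this loss.

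The results are stated in Section~\ref{sec:statements} and proved in Sections~\ref{sec:proofA} and \ref{sec:proofB}. Section~\ref{sec:example} gives examples, and Section~\ref{sec:remarks} discusses the limits of the method.

\section{Statements}\label{sec:statements}

Throughout, $(S,\fm,\bk)$ is a regular local ring of characteristic $p>0$ and dimension $n\ge2$, and $U=\Spec S\smallsetminus\{\fm\}$. Logarithms are to base $2$. A \emph{finite free complex} is a bounded complex $F$ of finitely generated free modules, with differentials $d_i\colon F_i\to F_{i-1}$. We write $r_i=\rk d_i$ for the rank over the fraction field of $S$. Put
\[
B_p(n):=p^{\,n/(p-1)}\cdot2^{-2\sqrt{n\log n}-p-4},\qquad\text{so that}\qquad B_2(n)=2^{\,n-2\sqrt{n\log n}-6}.
\]

\begin{theorem}\label{thm:A}
Let $F$ be a finite free complex over $S$ whose homology is nonzero and of finite length. Let $I\subset\ZZ$ contain at least one of any two consecutive integers. Then
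\[
\sum_{i\in I}r_i\;\ge\;B_p(n).
\]
In particular this holds for the set of even integers and for the set of odd integers.
\end{theorem}

\begin{corollary}\label{cor:consecutive}
Let $N$ be a finitely generated $S$-module whose support has a minimal prime of height $c\ge2$. Then two consecutive syzygy modules of $N$ both have rank at least $B_p(c)/n$. Hence three consecutive Betti numbers of $N$ are at least $B_p(c)/n$.
\end{corollary}

\subsection*{Hypersurfaces}
For a module $N$ over a local ring $R$, let $\Syz^R_jN$ be the image of the $j$th differential in its minimal free resolution.

\begin{theorem}\label{thm:B}
Let $f\in S$ be a prime element and $R=S/(f)$. Let $N\ne0$ be a finitely generated $S$-module with $f\in\fm\cdot\ann_SN$, and let $c$ be the height in $S$ of any minimal prime of its support. Then $c\ge2$, and for every $j\ge n-1$ the maximal Cohen--Macaulay module $\Syz_j^RN$ satisfies
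\[
\rk_R\Syz^R_jN\;\ge\;B_p(c).
\]
In particular, if $p=2$ and $N$ has finite length, this rank is at least $2^{\,n-2\sqrt{n\log n}-6}$.
\end{theorem}

\begin{corollary}\label{cor:C}
Let $X\subset\PP^{n-1}$, $n\ge3$, be a smooth hypersurface of degree $d\ge2$ over a field of characteristic $p$, with homogeneous coordinate ring $R$. Let $N\ne0$ be a finitely generated graded $R$-module killed by all forms of degree $d-1$. For $j\ge n-1$, the sheaf associated with the $j$th graded syzygy of $N$ is an aCM bundle on $X$ of rank at least $B_p(n)$.
\end{corollary}

Since $p^{1/(p-1)}>\sqrt2$ for $p\le5$, the number $B_p(n)$ exceeds the bound conjectured in \cite{BGS} when $p\in\{2,3,5\}$ and $n$ is large. The threshold for $n$ depends only on $p$.

\begin{remark}[rank versus number of generators]\label{rem:size}
An MCM $R$-module of rank $\rho$ with $s$ minimal generators is the cokernel of an $s\times s$ matrix over $\fm$ whose determinant is a unit times $f^\rho$. Thus $\rho\ge s/\ord(f)$. For $N$ of finite length as in Theorem~\ref{thm:B}, the total rank theorem gives $s\ge2^{n-1}$, and so $\rho\ge2^{n-1}/\ord(f)$. This is stronger than Theorem~\ref{thm:B} when $\ord(f)$ is small, and says nothing when $\ord(f)\ge2^{n-1}$. The new content of Theorem~\ref{thm:B} is its uniformity in $f$, which is also a feature of the conjecture in \cite{BGS}.
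\end{remark}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proofA}

For a bounded complex $Y$ with homology of finite length, put $h(Y)=\sum_i\ell(H_i(Y))$. This number is invariant under shifts and subadditive in short exact sequences.

Let $\Phi$ denote base change along the Frobenius endomorphism of $S$. On a finite free complex it raises the entries of the matrices to the $p$th power. By Kunz's theorem \cite{Ku}, $\Phi$ is exact. Hence $\ell(\Phi M)=p^n\ell(M)$ for every module $M$ of finite length. A \emph{two-term complex} is a finite free complex concentrated in degrees $1$ and $0$; either term may be zero.

\subsection*{The Tate construction}
Let $G=\ZZ/p$. For a bounded complex $Y$ of $S[G]$-modules, let $\hH^j(Y)$ be its Tate hypercohomology. These $S$-modules are $2$-periodic in $j$ and take short exact sequences to long exact sequences. They vanish if $Y$ is acyclic or consists of induced modules. The tensor product of an induced module with any $S[G]$-module is induced.

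If $H(Y)$ has finite length, put $\tau(Y)=\ell(\hH^0(Y))+\ell(\hH^1(Y))$. Each Tate group of a module is a subquotient of that module. Filtering $Y$ by its canonical truncations therefore gives the Smith inequality
\begin{equation}\label{eq:smith}
\tau(Y)\le2h(Y).
\end{equation}

For a finite free complex $X$, the group $G$ acts on $X^{\otimes p}$ by cyclic permutation, with the Koszul signs. We use three observations, valid for every bounded complex $Y$ of $S[G]$-modules.

(a) Let $L$ be a finitely generated free module, and let $L[i]$ be $L$ placed in homological degree $i$. The sign in the action on $L[i]^{\otimes p}$ is $(-1)^{i(p-1)}$, which is $1$ in $S$. A basis $(e_a)$ of $L$ splits $L^{\otimes p}$ into the trivial module spanned by the $e_a^{\otimes p}$ and an induced module. Hence
\[
\hH^j\bigl(Y\otimes L[i]^{\otimes p}\bigr)\cong\hH^{j+pi}(Y)\otimes\Phi L .
\]
For $v=\sum v_ae_a$, the first component of $v^{\otimes p}$ is $\sum v_a^pe_a^{\otimes p}$. So the map $S[i]\to L[i]$ given by $v$ induces $y\mapsto y\otimes\Phi v$, where $\Phi v=1\otimes v\in\Phi L$.

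(b) Let $0\to X'\to X\to X''\to0$ be an exact sequence of finite free complexes. Filter $X^{\otimes p}$ by the number of factors lying in $X'$. The extreme quotients are $X'^{\otimes p}$ and $X''^{\otimes p}$. The others are induced, since $G$ acts freely on the proper nonempty subsets of $G$. We obtain a long exact sequence
\[
\hH^j(Y\otimes X'^{\otimes p})\to\hH^j(Y\otimes X^{\otimes p})\to\hH^j(Y\otimes X''^{\otimes p})\to\hH^{j+1}(Y\otimes X'^{\otimes p}),
\]
natural in the given short exact sequence.

(c) Let $C_i$ be the contractible complex $S\xrightarrow{1}S$ in degrees $i$ and $i-1$. Apply (b) to $0\to S[i-1]\to C_i\to S[i]\to0$. Since $Y\otimes C_i^{\otimes p}$ is acyclic, the connecting map is an $S$-linear isomorphism
\[
\gamma_i\colon\hH^{j+pi}(Y)\longrightarrow\hH^{j+1+p(i-1)}(Y).
\]

The next lemma is a form of the known identification of the Tate construction with the Frobenius twist; compare \cite{NS}, and \cite{Va} for $p=2$. We include a proof.

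\begin{lemma}\label{lem:tate}
If $X$ is a finite free complex with homology of finite length, then $\tau(X^{\otimes p})=2p^nh(X)$.
\end{lemma}

\begin{proof}
Let $X$ first be any finite free complex. A cycle $z\in X_i$ is a map $S[i]\to X$, and so induces a map $\hH^{j+pi}(S)\to\hH^j(X^{\otimes p})$. This map is additive in $z$ and is multiplied by $s^p$ when $z$ is multiplied by $s$: apply (a) to the map $S^2[i]\to X$ given by a pair of cycles. It vanishes when $z$ is a boundary, because $z$ then factors through $C_{i+1}$. We get natural maps
\[
\theta^j_X\colon\bigoplus_i\hH^{j+pi}(S)\otimes\Phi H_i(X)\longrightarrow\hH^j(X^{\otimes p}).
\]
Each $\hH^l(S)$ is free of rank one over $S$.

Consider a short exact sequence as in (b), with connecting map $\partial$ in homology. As $\Phi$ is exact, the sources of the maps $\theta$ form a long exact sequence with connecting maps $\gamma_i\otimes\Phi\partial$. The maps $\theta$ commute with the connecting maps. Indeed, lifting a cycle of $X''_i$ to $X_i$ defines a morphism from the short exact sequence of (c) to the given one, and (b) is natural.

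By (a), $\theta_X^j$ is bijective when $X$ has a single nonzero term. By the five lemma and induction on the number of nonzero terms, it is always bijective. If $H(X)$ has finite length, each $\hH^j(X^{\otimes p})$ therefore has length $p^nh(X)$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $Y$ be a bounded complex of $S[G]$-modules with homology of finite length, and let $T$ be a two-term complex. Then
\[
\tau(Y\otimes T^{\otimes p})=\tau(Y\otimes\Phi T),
\]
where $G$ acts trivially on $\Phi T$.
\end{lemma}

\begin{proof}
Write $T=(A\colon L_1\to L_0)$ and apply (b) to $0\to L_0\to T\to L_1[1]\to0$. By (a), the connecting map has the form
\[
\hH^{j+p}(Y)\otimes\Phi L_1\longrightarrow\hH^{j+1}(Y)\otimes\Phi L_0 .
\]
An element $v\in L_1$ defines a map $C_1\to T$ with components $v$ and $Av$. By naturality, the connecting map sends $y\otimes\Phi v$ to $\gamma_1(y)\otimes\Phi(Av)$. So it equals $\gamma_1\otimes\Phi A$.

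Now $\gamma_1$ is an isomorphism. Summing over the two parities of $j$, we find that $\tau(Y\otimes T^{\otimes p})$ is the sum of the lengths of the kernel and cokernel of
\[
1\otimes\Phi A\colon\bigl(\hH^0(Y)\oplus\hH^1(Y)\bigr)\otimes\Phi L_1\longrightarrow\bigl(\hH^0(Y)\oplus\hH^1(Y)\bigr)\otimes\Phi L_0 .
\]
The long exact sequence of the mapping cone $Y\otimes\Phi T$ gives the same value for $\tau(Y\otimes\Phi T)$.
\end{proof}

\begin{proposition}\label{prop:step}
Let $X$ be a finite free complex with homology of finite length, and let $W$ be a tensor product of finitely many two-term complexes. Then
\[
p^n\,h(X\otimes W)\;\le\;h\bigl(X^{\otimes p}\otimes\Phi W\bigr).
\]
\end{proposition}

\begin{proof}
Write $W=T_1\otimes\dots\otimes T_s$. Then $(X\otimes W)^{\otimes p}\cong X^{\otimes p}\otimes T_1^{\otimes p}\otimes\dots\otimes T_s^{\otimes p}$ equivariantly. Apply Lemma~\ref{lem:two} to each $T_a$ in turn, with $Y$ the product of all the other factors. Together with Lemma~\ref{lem:tate} and \eqref{eq:smith}, this gives
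\[
2p^nh(X\otimes W)=\tau\bigl((X\otimes W)^{\otimes p}\bigr)=\tau\bigl(X^{\otimes p}\otimes\Phi W\bigr)\le2h\bigl(X^{\otimes p}\otimes\Phi W\bigr).\qedhere
\]
\end{proof}

The point is that the right side contains $\Phi W$, which has the same number of tensor factors as $W$, rather than $W^{\otimes p}$.

\subsection*{Short complexes}
This subsection does not use the characteristic. Let $\cH$ be a vector bundle on the punctured spectrum of a local ring. We say that a ring element $x$ \emph{controls} $\cH$ if multiplication by $x$ on $\cH$ factors through a free sheaf of finite rank. No bound is placed on that rank.

Control is preserved by direct sums, duals and restriction to quotient rings. If $x$ controls $\cH$ and $x'$ controls $\cH'$, then $xx'$ controls $\cH\otimes\cH'$.

\begin{lemma}\label{lem:middle}
Let $A$ be a Cohen--Macaulay local ring of dimension $m\ge3$, with punctured spectrum $V$ and a system of parameters $\mathbf x=(x_1,\dots,x_m)$. Let $\cH$ be a vector bundle of constant rank $\varrho$ on $V$ that is controlled by every $x_j$. Then
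\[
\ell\bigl(H^i(V,\cH)\bigr)\le\varrho\cdot\ell\bigl(A/(\mathbf x)\bigr)\qquad(1\le i\le m-2).
\]
\end{lemma}

\begin{proof}
In this range $H^i(V,\cO_V)=0$, so every $x_j$ kills $H^i(V,\cH)$. Let $A'=A/(x_1)$, with punctured spectrum $V'$, and let $\cH'=\cH/x_1\cH$. The sequence $0\to\cH\xrightarrow{x_1}\cH\to\cH'\to0$ shows that $H^i(V,\cH)$ is both a submodule of $H^i(V',\cH')$ and a quotient of $H^{i-1}(V',\cH')$. If $m\ge4$, one of $i$ and $i-1$ lies between $1$ and $m-3$, and we conclude by induction on $m$.

Let $m=3$, so that $i=1$, and put $M=H^0(V',\cH')$. Multiplication by $x_2$ on $\cH'$ is injective and factors through a free sheaf. Since $H^0(V',\cO_{V'})=A'$, the module $M$ is finitely generated. It equals the module of sections of its own sheaf on $V'$, so it is zero or has depth $2$. It is free of rank $\varrho$ at every minimal prime of $A'$. Therefore
\[
\ell\bigl(M/(x_2,x_3)M\bigr)=e(x_2,x_3;M)=\varrho\cdot\ell\bigl(A/(\mathbf x)\bigr).
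\]
Finally, $H^1(V,\cH)$ is a quotient of $M/(x_2,x_3)M$.
\end{proof}

We also need a standard estimate from the theory of generalized Cohen--Macaulay modules; compare \cite{SV}.

\begin{lemma}\label{lem:koszul}
Let $(A,\fm)$ be a Noetherian local ring of dimension $m$, and let $K$ be the Koszul complex on a system of parameters $\mathbf g$. Let $M$ be a finitely generated module with $\lambda(M):=\sum_{q<m}\ell(H^q_\fm(M))<\infty$. Then
\[
h(K\otimes M)\le e(\mathbf g;M)+2^{m+1}\lambda(M),
\]
where the multiplicity is taken in dimension $m$.
\end{lemma}

\begin{proof}
We have $K\otimes M\simeq K\otimes R\Gamma_\fm(M)$. In the resulting spectral sequence, $H_a(K\otimes H^q_\fm(M))$ contributes to homological degree $a-q$. As $a\le m$, only terms with $q<m$ contribute in positive degrees. Thus $\sum_{i>0}\ell(H_i(K\otimes M))\le2^m\lambda(M)$. By Serre's theorem the Euler characteristic of $K\otimes M$ is $e(\mathbf g;M)$. Hence $\ell(H_0(K\otimes M))\le e(\mathbf g;M)+2^m\lambda(M)$.
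\end{proof}

\begin{proposition}\label{prop:short}
Let $J=(g_1,\dots,g_n)$ be a parameter ideal of $S$, and let $w\ge1$ be an integer. Let $Q$ be a finite free complex concentrated in degrees $0,\dots,b$, where $b+3\le n$. Suppose that the homology sheaves of $Q$ on $U$ are vector bundles, of total rank $\varrho$, and that each is controlled by all of $g_1^w,\dots,g_n^w$. Then
\[
h(Q\otimes S/J)\;\le\;6(b+3)\,(2w)^{b+3}\,\varrho\cdot\ell(S/J).
\]
\end{proposition}

\begin{proof}
Put $m=b+3$, $A=S/(g_{m+1},\dots,g_n)$, $\mathbf g=(g_1,\dots,g_m)$ and $e=\ell(S/J)=\ell(A/(\mathbf g))$. The ring $A$ is Cohen--Macaulay of dimension $m$. Let $V$ be its punctured spectrum, and put $Q_A=Q\otimes A$ and $M_i=H_i(Q_A)$.

A bounded complex of vector bundles with locally free homology is locally split. Therefore the sheaves $\cH_i=\widetilde M_i|_V$ are the restrictions of the homology sheaves of $Q|_U$. Lemma~\ref{lem:middle}, applied with $x_j=g_j^w$, gives
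\[
\Lambda:=\sum_{s=1}^{m-2}\sum_{i=0}^b\ell\bigl(H^s(V,\cH_i)\bigr)\le(m-2)\,w^m\varrho\,e .
\]

The complex $R\Gamma_\fm(Q_A)$ has no cohomology in degrees below $m-b=3$. So $M_i$ is the hypercohomology group $\mathbb H^{-i}(V,Q_A)$ for every $i\ge0$. Consider the spectral sequence
\[
E_2^{s,-q}=H^s(V,\cH_q)\ \Longrightarrow\ \mathbb H^{s-q}(V,Q_A).
\]
Its edge map $M_i\to H^0(V,\cH_i)$ has kernel $H^0_\fm(M_i)$ and cokernel $H^1_\fm(M_i)$. The kernel is filtered by subquotients of the groups $H^s(V,\cH_{i+s})$ with $1\le s\le b$. The cokernel is filtered by subquotients of the groups $H^s(V,\cH_{i+s-1})$ with $2\le s\le b+1=m-2$. Moreover $H^{s+1}_\fm(M_i)=H^s(V,\cH_i)$ for $s\ge1$. Adding these three contributions, $\sum_i\lambda(M_i)\le3\Lambda$.

Let $K$ be the Koszul complex on $\mathbf g$ over $A$, so that $Q\otimes S/J\simeq K\otimes_AQ_A$. We have $e(\mathbf g;M_i)=e\cdot\rk\cH_i$. Filter $Q_A$ by its canonical truncations and apply Lemma~\ref{lem:koszul}:
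\[
h(Q\otimes S/J)\le\sum_ih(K\otimes_AM_i)\le\varrho e+3\cdot2^{m+1}\Lambda\le6m(2w)^m\varrho e.\qedhere
\]
\end{proof}

For $\varrho=0$ the proposition says that a complex of length at most $n-3$ which is exact on $U$ is exact. In this sense it is a quantitative version of the new intersection theorem over a regular ring.

\subsection*{Cutting the complex}
Let $F$ and $I$ be as in Theorem~\ref{thm:A}, and put $\rho=\sum_{i\in I}r_i$. Replacing $S$ by $S[t]_{\fm S[t]}$ changes neither ranks nor lengths, so we may assume that $\bk$ is infinite.

Let $\fa$ be the ideal of those $g\in S$ for which multiplication by $g$ on $F$ is null-homotopic. It is the annihilator of the class of the identity in $H_0(\Hom(F,F))=H_0(F\otimes F^\vee)$. This class is nonzero, and $F$ is locally contractible on $U$. Hence $\fa$ is $\fm$-primary and
\begin{equation}\label{eq:start}
\ell(S/\fa)\le h(F\otimes F^\vee).
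\end{equation}
Let $J=(g_1,\dots,g_n)\subset\fa$ be a minimal reduction. Lech's inequality \cite{Le} states that $e(\fa)\le n!\,\ell(S/\fa)$ for an $\fm$-primary ideal in a regular local ring of dimension $n$. Thus
\begin{equation}\label{eq:lech}
\ell(S/J)=e(\fa)\le n!\,\ell(S/\fa).
\end{equation}

On $U$, the sheaf $\cE_i=\operatorname{im}d_i=\ker d_{i-1}$ is a vector bundle of rank $r_i$. Every $g\in\fa$ controls $\cE_i$: if $g=d\sigma+\sigma d$, then multiplication by $g$ on $\cE_i$ is the composite $\cE_i\xrightarrow{\sigma}F_i\xrightarrow{d_i}\cE_i$.

Filter $F$ by the subcomplexes $F_{<i}$, $i\in I$. Successive elements of $I$ differ by $1$ or $2$, so each quotient is of one of two kinds:
\begin{itemize}
\item a single module $F_i$, with $i,i+1\in I$, which is free of rank $r_i+r_{i+1}$;
\item a complex $F_{i+1}\to F_i$, with $i,i+2\in I$, whose kernel and cokernel on $U$ are $\cE_{i+2}$ and $\cE_i$.
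\end{itemize}
Shift these quotients into degrees $1$ and $0$, and let $T$ be their direct sum. Then $T$ is a two-term complex. Its homology sheaves on $U$ are vector bundles of total rank $2\rho$, controlled by every element of $\fa$. The same is true of the two-term complex $T'$ given by the transposed matrix. The filtration and its dual give
\begin{equation}\label{eq:cut}
h(F\otimes Y)\le h(T\otimes Y),\qquad h(F^\vee\otimes Y)\le h(T'\otimes Y)
\end{equation}
for every bounded complex $Y$ with homology of finite length.

Note that $\rho\ge1$. Otherwise $T$ would be exact on $U$, so its matrix would be square with determinant invertible on $U$. As $n\ge2$, that determinant would be a unit. Then $T$, and hence $F$, would be exact.

\subsection*{Conclusion}
Define $W_0=T'$ and $W_{k+1}=T^{\otimes(p-1)}\otimes\Phi W_k$, so that
\[
W_k=\bigl(T\otimes\Phi T\otimes\dots\otimes\Phi^{k-1}T\bigr)^{\otimes(p-1)}\otimes\Phi^kT'.
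\]
Apply Proposition~\ref{prop:step}, and then apply \eqref{eq:cut} to $p-1$ of the factors $F$:
\[
p^nh(F\otimes W_k)\le h\bigl(F^{\otimes p}\otimes\Phi W_k\bigr)\le h(F\otimes W_{k+1}).
\]
By \eqref{eq:start} and \eqref{eq:cut} we have $h(F\otimes W_0)\ge\ell(S/\fa)$. Therefore
\begin{equation}\label{eq:lower}
h(F\otimes W_k)\ge p^{nk}\,\ell(S/\fa)\qquad(k\ge0).
\end{equation}

We now bound the same number from above. Each $g_j$ is null-homotopic on $F$, so the tensor product of $F$ with the Koszul complex on $g_1,\dots,g_n$ is a direct sum of $2^n$ shifts of $F$. That Koszul complex resolves $S/J$. With $Q=T\otimes W_k$, inequality \eqref{eq:cut} gives
\begin{equation}\label{eq:upper}
2^nh(F\otimes W_k)=h(F\otimes W_k\otimes S/J)\le h(Q\otimes S/J).
\end{equation}

The complex $Q$ is a tensor product of $b=(p-1)k+2$ two-term complexes, so it lies in degrees $0,\dots,b$. By the K\"unneth formula, its homology sheaves on $U$ are vector bundles of total rank $(2\rho)^b$. If $g$ controls a bundle, then $g^{p^i}$ controls its $i$th Frobenius pull-back. So the homology sheaves of $Q$ are controlled by each $g_j^w$, where
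\[
w=1+(p-1)(1+p+\dots+p^{k-1})+p^k=2p^k .
\]
Combine \eqref{eq:lower}, \eqref{eq:upper}, Proposition~\ref{prop:short} and \eqref{eq:lech}, and cancel $\ell(S/\fa)$. We obtain
\begin{equation}\label{eq:main}
2^n\,p^{nk}\;\le\;6(b+3)\,n!\,(4p^k)^{b+3}\,(2\rho)^b\qquad\text{whenever } b=(p-1)k+2\le n-3 .
\end{equation}
This inequality involves no invariant of $F$ other than $\rho$.

It remains to choose $k$. Put $\alpha=(\log p)/(p-1)\le1$ and $L=\sqrt{n\log n}$, so that
\[
\log B_p(n)=\alpha n-2L-p-4 .
\]
Since $\rho\ge1$, we may assume that this number is positive. Then $n>2L+p+4$, which forces $n>16$ and $L>8$. Choose $k$ with $L\le b<L+p-1$. Then $8<b\le n-3$, so \eqref{eq:main} applies. We have $k\log p=\alpha(b-2)$, and therefore
\begin{gather*}
\log(2^np^{nk})\ge\alpha nb-n,\qquad \log(4p^k)\le b,\\
\log\bigl(6(b+3)\bigr)\le b,\qquad \log n!\le n\log n-n .
\end{gather*}
The last two inequalities hold as soon as $b\ge6$ and $n\ge6$. Taking logarithms in \eqref{eq:main} and dividing by $b$, we get
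\[
\log\rho\;\ge\;\alpha n-\frac{n\log n}{b}-b-5\;\ge\;\alpha n-2L-p-4=\log B_p(n).
\]
This proves Theorem~\ref{thm:A}.\qed

\begin{proof}[Proof of Corollary \ref{cor:consecutive}]
Let $F$ be the minimal free resolution of $N$, and localize it at the given prime. The ranks $r_i$ do not change, and the homology becomes nonzero of finite length over a regular local ring of dimension $c$. Put $I=\{i\in\ZZ:r_i<B_p(c)/n\}$. At most $n$ of the $r_i$ are nonzero, so $\sum_{i\in I}r_i<B_p(c)$. By Theorem~\ref{thm:A}, the set $I$ omits two consecutive integers $i$ and $i+1$. Thus $r_i$ and $r_{i+1}$ are at least $B_p(c)/n$, and so are the ranks of $F_{i-1}$, $F_i$ and $F_{i+1}$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:proofB}

We use Shamash's theorem \cite{Sh}; see also \cite[\S7]{Ei} and \cite[\S3.3]{Av}. It states that if $f$ is a nonzerodivisor lying in $\fm\cdot\ann_SN$, then the Betti numbers of $N$ over $R=S/(f)$ are
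\begin{equation}\label{eq:shamash}
\beta^R_j(N)=\sum_{l\ge0}\beta^S_{j-2l}(N).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Since $f\notin\fm f$, the ideal $\ann_SN$ strictly contains the prime ideal $(f)$. Hence $c\ge2$, and $N$ is a torsion module over both $S$ and $R$.

Let $r_i$ be the ranks of the differentials in the minimal $S$-free resolution of $N$. They vanish unless $1\le i\le n$, and $\beta_i^S(N)=r_i+r_{i+1}$ for all $i\in\ZZ$. Put $s_j=\sum_{l\ge0}r_{j-2l}$. Then $s_0=0$, and \eqref{eq:shamash} gives $s_j+s_{j+1}=\beta^R_j(N)$ for $j\ge0$. The ranks of the syzygies of $N$ over $R$ satisfy the same recursion, with the same initial value $\rk_RN=0$. So $\rk_R\Syz^R_jN=s_j$, and for $j\ge n-1$ this reads
\begin{equation}\label{eq:parity}
\rk_R\Syz_j^RN=\sum_{i\equiv j\ (\mathrm{mod}\ 2)}r_i .
\end{equation}
Localize the $S$-resolution at the given minimal prime and apply Theorem~\ref{thm:A}. The right side of \eqref{eq:parity} is then seen to be at least $B_p(c)$. Finally, $\Syz^R_jN$ is MCM by the depth lemma, because $R$ is Cohen--Macaulay of dimension $n-1\le j$.
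\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Let $f$ be the equation of $X$, and localize the polynomial ring at its irrelevant ideal $\fm$. Minimal graded resolutions localize to minimal resolutions. The module $N$ has finite length, and $f\in\fm\cdot\fm^{d-1}\subset\fm\cdot\ann N$. So Theorem~\ref{thm:B} applies with $c=n$. The sheaf of a graded MCM module on the smooth variety $X$ is locally free of the same rank and has no intermediate cohomology in any twist.
\end{proof}

\section{The examples}\label{sec:example}

\subsection*{The residue field}
For the Koszul resolution of $\bk$ we have $r_i=\binom{n-1}{i-1}$, and both parity sums equal $2^{n-2}$. By \eqref{eq:parity}, the high syzygies of $\bk$ over $S/(f)$ have rank $2^{n-2}$ for every prime $f\in\fm^2$. For $p=2$, the base $2$ in Theorems~\ref{thm:A} and \ref{thm:B} is therefore optimal. More precisely, let $\rho(f)$ be the least rank of a module $\Syz^R_jN$ as in Theorem~\ref{thm:B}, with $N$ of finite length. Then for every prime $f\in\fm^2$ in characteristic $2$,
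\[
n-2\sqrt{n\log n}-6\;\le\;\log\rho(f)\;\le\;n-2 .
\]

\subsection*{Unbalanced pure resolutions}
Let $D\ge2$ and consider the degree sequence
\[
(\delta_0,\dots,\delta_n)=\bigl(0,\,1,\,D,\,2D,\,\dots,\,(n-1)D\bigr).
\]
Over any field there is a graded module $N_D$ of finite length, in $n$ variables, with a pure resolution of this type \cite{ES}. By the Herzog--K\"uhl equations \cite{HK}, its Betti numbers are $\beta_i=\kappa/\prod_{j\ne i}|\delta_j-\delta_i|$ for some $\kappa>0$. Thus
\[
r_1=\beta_0=\frac{\kappa}{(n-1)!\,D^{n-1}},\qquad r_i\le\beta_i\le\frac{\kappa}{(D-1)^n}\quad(i\ge2).
\]
For fixed $n$, the ratio $\sum_{i\ge2}r_i\big/\sum_ir_i$ tends to $0$ as $D\to\infty$. So the even parity sum is not bounded below by any fixed fraction of the total rank.

The socle of $N_D$ lies in degree $(n-1)D-n$, so Corollary~\ref{cor:C} applies on every smooth hypersurface of degree greater than $(n-1)D$. The even syzygies of $N_D$ then give aCM bundles whose rank is an arbitrarily small fraction of their number of generators. Theorem~\ref{thm:B} bounds that rank from below independently of $D$.

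\section{Remarks}\label{sec:remarks}

\begin{remark}[arbitrary MCM modules]
Theorem~\ref{thm:B} bounds the rank of the whole syzygy. It makes no claim about proper direct summands, or about modules $N$ for which $f$ is a minimal generator of $\ann N$. The conjecture of \cite{BGS} concerns these as well. The finite filtration behind \eqref{eq:cut} uses the fact that $F$ is a bounded $\ZZ$-graded complex. An arbitrary matrix factorization is only $\ZZ/2$-graded, and we have no substitute for that filtration.
\end{remark}

\begin{remark}[individual syzygies]
Corollary~\ref{cor:consecutive} does not say which two syzygies are large, so it gives no bound for a prescribed $r_i$. Proposition~\ref{prop:short} would allow $F$ to be cut into longer pieces, which would lead to longer runs of large syzygies. However, our proof of Lemma~\ref{lem:two} uses that $T$ is determined by a single connecting map, and it does not extend to such pieces.
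\end{remark}

\begin{remark}[the characteristic]
Positive characteristic enters through Proposition~\ref{prop:step}. The base $p^{1/(p-1)}$ tends to $1$ as $p$ grows, so reduction modulo $p$ gives nothing in characteristic zero. In fact Theorem~\ref{thm:A} with base $2$ is false there. Iyengar and Walker \cite{IW} constructed finite free complexes with nonzero homology of finite length and total rank less than $2^n$. The external tensor powers of one of these have total rank at most $(2-\varepsilon)^{n'}$ in dimension $n'$, for a fixed $\varepsilon>0$. Their examples are not resolutions of modules, and for resolutions the question in characteristic zero remains unanswered here.
\end{remark}

\end{document}
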